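# On the $x$-$y$ Symmetry of Correlators of Non-Commuting Matrices via Laplace Transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** For one unitarily invariant random matrix, the $x$-$y$ interchange of Topological Recursion converts higher order free cumulants into moments. We extend this functional relation to any number of non-commuting matrices, in every order $n$ and genus $g$. It is a finite sum over ribbon graphs and is symmetric in $x$ and $y$. We deduce an analytic subordination theorem in all orders and genera. It expresses every correlator of a self-adjoint polynomial in free variables through the correlators of the single variables, at all non-real arguments. If the latter live on compact curves, the former live on one compact curve independent of $g$ and $n$. At regular ramification points they satisfy the loop equations of Topological Recursion.

## 1. Introduction

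Topological Recursion (TR) [EO] attaches a family of correlators to a spectral curve $(\Sigma,x,y,B)$. Their behaviour under the interchange of $x$ and $y$ is by now understood. A functional relation was conjectured in [BCGLS]. Hock derived it in genus zero, as a sum over trees, from an assumption on loop insertion operators [H1]. It was proved in general in [A1], see also [H2].

The same relation has a second meaning. For one unitarily invariant random matrix it converts higher order free cumulants into moments [BCGLS], which answered a question of [CMSS]. Since cumulants of independent matrices add, this determines all fluctuations of a sum $M_1+M_2$.

Free probability is, however, a theory of non-commuting variables, and one wants the fluctuations of $M_1M_2+M_2M_1$ or of any other polynomial. In first order this problem is solved by two tools:

- The operator-valued $R$-transform [V] relates the joint moments and the joint free cumulants.
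- Operator-valued subordination, combined with linearisation, gives the distribution of any self-adjoint polynomial in free variables [BMS].

This article extends both tools to all orders and genera.

To state the results, let $w=i_1\dots i_\ell$ run over non-empty words in the letters $1,\dots,d$, and write $b_w=b_{i_1}\cdots b_{i_\ell}$. A *system* is a family of numbers $\varphi^{(g)}(w_1,\dots,w_n)$, with $g\ge0$ and $n\ge1$, which is symmetric in the words and invariant under rotation of each word. The main example is the system of moments of $N\times N$ random matrices, defined by the expansion of classical cumulants
$$\mathrm k(\operatorname{Tr}M_{w_1},\dots,\operatorname{Tr}M_{w_n})\sim\sum_{g\ge0}N^{2-2g-n}\varphi^{(g)}(w_1,\dots,w_n).$$
Every system $\varphi$ has a system $\kappa$ of free cumulants (Definition 2.2).

Let $\mathcal B=M_m(\mathbb C)$ and $a=(a_1,\dots,a_d)\in\mathcal B^d$. For invertible $x_j,y_j\in\mathcal B$ we define the following power series in $a$:
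$$
\begin{aligned}
F^{(g)}_{n,0}(x_1,\dots,x_n)&=\sum_{w_1,\dots,w_n}\varphi^{(g)}(w_1,\dots,w_n)\prod_{j=1}^n\frac{\operatorname{Tr}(x_j^{-1}a)_{w_j}}{|w_j|}-\delta_{g,0}\delta_{n,1}\operatorname{Tr}\log x_1,\\
F^{(g)}_{0,n}(y_1,\dots,y_n)&=\sum_{w_1,\dots,w_n}\kappa^{(g)}(w_1,\dots,w_n)\prod_{j=1}^n\frac{\operatorname{Tr}(y_ja)_{w_j}}{|w_j|}+\delta_{g,0}\delta_{n,1}\operatorname{Tr}\log y_1 .
\end{aligned}
$$
Arguments in $\mathcal B\otimes M_r(\mathbb C)$ are allowed, with $a$ replaced by $a\otimes1$. The correlators are the differentials $d_1\cdots d_nF$, and we write $f\equiv f'$ if $d_1\cdots d_nf=d_1\cdots d_nf'$. As $m$ varies, the correlators determine the whole system, because no trace identity holds in all sizes.

Define $Y$ and $X$ by
$$dF^{(0)}_{1,0}=-\operatorname{Tr}(Y(x)\,dx),\qquad dF^{(0)}_{0,1}=\operatorname{Tr}(X(y)\,dy).$$
Then $Y$ is the $\mathcal B$-valued Cauchy transform of $\sum_i a_i\otimes M_i$, and $X(y)-y^{-1}$ is its $R$-transform. Let $\Delta X(y_1,y_2):\mathcal B\to\mathcal B$ send $h$ to the upper right block of $X\left(\begin{smallmatrix}y_1&h\\0&y_2\end{smallmatrix}\right)$.

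**Theorem 1.1.** *For every system, $X$ and $Y$ are inverse to each other. With $y_j=Y(x_j)$ we have*
$$F^{(0)}_{2,0}(x_1,x_2)\equiv F^{(0)}_{0,2}(y_1,y_2)-\log\det\Delta X(y_1,y_2),$$
*and for $2g-2+n>0$*
$$F^{(g)}_{n,0}(x_1,\dots,x_n)\equiv\sum_{\Gamma\in\mathcal G_{g,n}}\frac{\mathrm{wt}(\Gamma)}{|\mathrm{Aut}\,\Gamma|}.$$
*Here $\mathcal G_{g,n}$ is the finite set of Definition 4.1, and the weight of Definition 4.2 is formed from the functions $F^{(h)}_{0,k}$ at the points $y_j$. The same relations hold with $(x,X,F_{n,0})$ and $(y,Y,F_{0,n})$ interchanged.*

For a polynomial $P$ in $M_1,\dots,M_d$ without constant term, put
$$W^{(g)}_n[P](z_1,\dots,z_n)=\frac{\delta_{g,0}\delta_{n,1}}{z_1}+\sum_{k_1,\dots,k_n\ge1}\frac{\varphi^{(g)}(P^{k_1},\dots,P^{k_n})}{z_1^{k_1+1}\cdots z_n^{k_n+1}}.$$
A constant term would only shift the $z_j$.

**Theorem 1.2.** *Let $M_1,\dots,M_d$, $d\ge2$, be free and satisfy Assumption 5.2. Let $P$ be self-adjoint, let $(x(z),a)$ be its linearisation (5.6), and let $\theta_i(z)$ be the first order subordination functions of Proposition 5.3. Then*
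$$W^{(0)}_2[P]=\partial_{z_1}\partial_{z_2}\Big(\sum_{i=1}^dF^{(0)}_{2,0}[M_i]\big(\theta_i(z_1),\theta_i(z_2)\big)-\log\det(1-TJ)\Big),$$
*with the operators $T,J$ of (5.4). For $2g-2+n>0$,*
$$W^{(g)}_n[P]=(-1)^n\,\partial_{z_1}\cdots\partial_{z_n}\sum_{\Gamma\in\mathcal G_{g,n}}\frac{\mathrm{wt}(\Gamma)}{|\mathrm{Aut}\,\Gamma|},$$
*where the weight is formed from the functions (5.2) at the points $\theta(z_j)$. The right sides are holomorphic whenever all $z_j$ avoid the spectrum of $P$ in the reduced free product and a discrete set of real points in its complement.*

**Theorem 1.3.** *In the situation of Theorem 1.2 the following holds.*

*(a) Suppose that each $M_i$ is algebraic in the sense of Definition 6.1. Then there is one compact Riemann surface $\Sigma$ such that every $W^{(g)}_n[P]$ continues to a meromorphic function on $\Sigma^n$.*

*(b) The correlators of $P$ satisfy the linear and quadratic loop equations at every regular ramification point (Definition 6.2).*

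The first sentence of Theorem 1.1 is Voiculescu's relation [V]. For $d=m=1$, the second order formula is that of [CMSS], and the graph sum gives another expression for the relations of [BCGLS, H1]. Second order formulas are also known for sums [PV], for block Gaussian matrices [DMB], and for polynomials in a Wigner and a diagonal matrix [BCDF]. For polynomials in Haar unitary and deterministic matrices, Parraud writes the $1/N$ expansion of one trace through iterated integrals over free processes [P]. The case $(g,n)=(0,1)$ of Theorem 1.3(a) is due to Anderson [An2]. We know of no earlier functional relation beyond first order for several variables with arbitrary joint distribution.

The proof writes the passage from cumulants to moments as a Laplace transform over matrices of fixed size. The Gaussian representation of determinants behind this is classical, and it was combined with the $R$-transform in [MZ]. For one variable, integral forms of the $x$-$y$ formula appear in [H3, A3]. Decorated ribbon graphs go back to [K, Ba]. Our use of Schur complements on the free product follows ideas of [Ha, L].

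All results concern the coefficients of the $1/N$ expansion, and we do not estimate remainders. The loop equations of Theorem 1.3(b) cannot be improved to TR with the Bergman kernel, as Example 6.3 shows.

## 2. Unitarily Invariant Matrices as Prime Example

Let $M_1,\dots,M_d$ be Hermitian $N\times N$ random matrices with finite moments, whose joint law is invariant under simultaneous unitary conjugation. Take words $w_1,\dots,w_n$ with concatenation $i_1\dots i_\ell$, where $\ell\le N$. Let $\gamma\in S_\ell$ send each position to the cyclically next one in its word. Put
$$
\begin{aligned}
\varphi_N(w_1,\dots,w_n)&=\mathrm k(\operatorname{Tr}M_{w_1},\dots,\operatorname{Tr}M_{w_n}),\\
\kappa_N(w_1,\dots,w_n)&=N^\ell\,\mathrm k\big((M_{i_1})_{1\gamma(1)},\dots,(M_{i_\ell})_{\ell\gamma(\ell)}\big).
\end{aligned}
$$
For such an array $\alpha$ and a tuple $b$ of $\nu\times\nu$ matrices, write
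$$\mathsf F[\alpha](b)=\sum_{n\ge1}\frac1{n!}\sum_{w_1,\dots,w_n}\alpha(w_1,\dots,w_n)\prod_{j=1}^n\frac{\operatorname{Tr}b_{w_j}}{|w_j|}.$$

**Lemma 2.1.** *Let $G$ be a $\nu\times N$ matrix of independent standard complex Gaussians, and let $\Xi=GG^*/N$. Up to degree $N$ in $b$,*
$$e^{\mathsf F[\varphi_N](b)}=\mathbb E\,e^{\mathsf F[\kappa_N](\Xi b)}.$$

*Proof.* Take $G$ independent of the $M_i$. As a power series in $b$, the left side is
$$\mathbb E\det\Big(1-\sum_ib_i\otimes M_i\Big)^{-1}=\mathbb E\exp\sum_{i,p,q}(G^*b_iG)_{pq}(M_i)_{pq}.$$
By invariance and Schur–Weyl duality,
$$\mathrm k\big((M_{i_1})_{p_1q_1},\dots,(M_{i_\ell})_{p_\ell q_\ell}\big)=\sum_{\pi\in S_\ell}c_\pi\prod_s\delta_{q_s,p_{\pi(s)}}.$$
Choosing the $p_s$ distinct shows that $N^\ell c_\pi$ is $\kappa_N$ of the words read along the cycles of $\pi$. Hence, for any tuple $C$ of $N\times N$ matrices,
$$\log\mathbb E\exp\Big(N\sum_{i,p,q}(C_i)_{pq}(M_i)_{pq}\Big)=\mathsf F[\kappa_N](C).$$
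For $C_i=G^*b_iG/N$ we have $\operatorname{Tr}C_w=\operatorname{Tr}(\Xi b)_w$. ∎

By Wick's formula the moments of $\Xi$ are polynomials in $\hbar=1/N$:
$$\langle\Xi_{\alpha_1\beta_1}\cdots\Xi_{\alpha_\ell\beta_\ell}\rangle=\sum_{\sigma\in S_\ell}\hbar^{\ell-\#\sigma}\prod_s\delta_{\alpha_s,\beta_{\sigma(s)}},\tag{2.1}$$
where $\#\sigma$ is the number of cycles. From now on $\hbar$ is formal. For a system $\varphi$ we put $\varphi_\hbar=\sum_g\hbar^{2g-2+n}\varphi^{(g)}$.

**Definition 2.2.** The *free cumulants* $\kappa$ of a system $\varphi$ are defined by
$$e^{\mathsf F[\varphi_\hbar](b)}=\big\langle e^{\mathsf F[\kappa_\hbar](\Xi b)}\big\rangle\tag{2.2}$$
for tuples $b$ of every size. The variables $M_i$ are *free* if every cumulant containing two different letters vanishes.

These are the cumulants of [CMSS] for $g=0$ and of [BCGLS] in general. Remark 4.5 reproves that (2.2) is a bijection between systems. By Lemma 2.1, $\varphi_N$ has the asymptotic expansion $\varphi_{1/N}$ if and only if $\kappa_N$ has the expansion $\kappa_{1/N}$. In particular, independent unitarily invariant matrices with such expansions are free.

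## 3. Laplace Transform and Correlators

We first recall formal integrals. Let $S=\hbar^{-1}S_0+S_1+\hbar S_2+\dots$ be a function on a finite-dimensional space, possibly depending on parameters. Its Taylor coefficients may be power series in $a$. Let $v_*$ be a critical point of $S_0$ with invertible Hessian $H$. Define
$$\int f\,e^{S}\,dv:=\frac{e^{S(v_*)}}{\sqrt{\det(-H)}}\;\mathbb E_h\Big[f(v_*+h)\,e^{S(v_*+h)-S(v_*)-H(h,h)/2\hbar}\Big],$$
where $\mathbb E_h$ is given termwise by Wick's formula with covariance $-\hbar H^{-1}$. We write $\doteq$ for equality up to a non-zero factor independent of the parameters. Branches of roots and logarithms are chosen locally.

**Lemma 3.1.** *Formal integrals obey the rules of linear substitution and of differentiation under the integral sign. They obey Fubini's rule whenever the inner Hessian is invertible. Moreover,*
$$\iint e^{S(v')+\langle p,v-v'\rangle/\hbar}\,dv'\,dp\doteq e^{S(v)}.\tag{3.1}$$

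*Proof.* Apart from the prefactor, each coefficient in $\hbar$ is a polynomial in finitely many Taylor coefficients and in $1/\det H$. So each rule is a family of rational identities. For real Taylor coefficients and imaginary $\hbar$, the formal integral is, up to a constant, the stationary phase expansion of an actual integral with a cut-off. This expansion is uniform in parameters [Hö, §7.7]. The identities therefore hold for real coefficients, and hence identically.

In (3.1) the critical point has $v'=v$. The determinant of the Hessian is constant, and the $v'v'$ block of its inverse vanishes. So no contraction contributes. ∎

For $x,y\in\mathcal B\otimes M_r(\mathbb C)$ and $\nu=mr$, put
$$Z(x)=(\det x)^{-1/\hbar}\,e^{\mathsf F[\varphi_\hbar](x^{-1}a)},\qquad Z^\vee(y)=(\det y)^{1/\hbar-\nu}\,e^{\mathsf F[\kappa_\hbar](ya)}.$$
Thus $\log Z(x)=\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}F^{(g)}_{n,0}(x,\dots,x)$. The same holds for $\log Z^\vee$ and $F^{(g)}_{0,n}$, with the additional term $-\operatorname{Tr}1\cdot\operatorname{Tr}\log y$.

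**Proposition 3.2.** *At the critical points which reduce to $xy=1$ for $a=0$,*
$$Z(x)\doteq\int Z^\vee(y)\,e^{-\operatorname{Tr}(xy)/\hbar}\,dy,\qquad Z^\vee(y)\doteq\int Z(x)\,e^{\operatorname{Tr}(xy)/\hbar}\,dx.\tag{3.2}$$

*Proof.* For $a=0$ both critical points are non-degenerate, so they extend uniquely as power series in $a$. The substitution $y=\Xi x^{-1}$ has Jacobian $(\det x)^{-\nu}$. It turns the first integral into
$$(\det x)^{-1/\hbar}\int(\det\Xi)^{1/\hbar-\nu}\,e^{-\operatorname{Tr}\Xi/\hbar}\,e^{\mathsf F[\kappa_\hbar](\Xi x^{-1}a)}\,d\Xi.$$
By Lemma 3.1 we may expand in $a$ under the integral sign. Each coefficient is the formal integral, at $\Xi=1$, of a polynomial in $\Xi$.

For $\hbar=1/N$ and $N\ge\nu$, the weight $(\det\Xi)^{N-\nu}e^{-N\operatorname{Tr}\Xi}$ is proportional to the density of $GG^*/N$ on positive matrices. By Laplace's method, the normalised formal integral of a polynomial is the asymptotic expansion of its expectation, which is (2.1). Now (2.2) gives the first identity. Insert it into the second integral and apply Fubini's rule and (3.1) to obtain the second. ∎

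We will expand (3.2) around block diagonal matrices. Let $\mathcal V$ be a finite-dimensional space of variables and $\mathcal P$ a space of parameters. An affine map $A:\mathcal V\oplus\mathcal P\to\mathcal B$ extends to $(\mathcal V\oplus\mathcal P)\otimes M_r(\mathbb C)$ for every $r$.

An *elementary trace function* is either $\operatorname{Tr}\log A$ or the trace of a product of affine maps and their inverses. This includes $\operatorname{Tr}1$. A *trace function of order $k$* is a symmetric function of $k$ arguments which is a linear combination of products of elementary ones, one for each argument. Power series in $a$ and contour integrals are allowed as linear combinations.

Let $f$ be elementary, and let $v_1,\dots,v_\ell\in\mathcal V$, each with its own parameter. With indices modulo $\ell$, define
$$D^\ell f(v_1,\dots,v_\ell)[h_1,\dots,h_\ell]=\partial_{t_1}\cdots\partial_{t_\ell}\Big|_{t=0}f\Big(\sum_sv_s\otimes e_{ss}+\sum_st_sh_s\otimes e_{s,s+1}\Big),\tag{3.3}$$
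and $D^0f=f$. For instance,
$$D^\ell\operatorname{Tr}\log=(-1)^{\ell-1}\operatorname{Tr}(v_1^{-1}h_1\cdots v_\ell^{-1}h_\ell).$$

**Lemma 3.3.** *For $v=\operatorname{diag}(v_1,\dots,v_r)$, a block diagonal parameter and $h=(h_{st})$,*
$$f(v+h)=\sum_sf(v_s)+\sum_{\ell\ge1}\frac1\ell\sum_{s_1,\dots,s_\ell}D^\ell f(v_{s_1},\dots,v_{s_\ell})[h_{s_1s_2},\dots,h_{s_\ell s_1}].$$

*Proof.* The part of degree $\ell$ is a sum of traces in which $\ell$ factors linear in $h$ alternate with block diagonal matrices. The $s$-th block of each of these matrices depends only on $v_s$ and its parameter. So this part equals
$$\sum_{s_1,\dots,s_\ell}\tau_\ell(v_{s_1},\dots,v_{s_\ell})[h_{s_1s_2},\dots,h_{s_\ell s_1}]$$
for a form $\tau_\ell$ independent of $r$, which we may take cyclically symmetric. For the matrix in (3.3), only the $\ell$ rotations of $(1,\dots,\ell)$ contribute to $t_1\cdots t_\ell$. Hence $D^\ell f=\ell\,\tau_\ell$. ∎

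## 4. Functional Relation

### 4.1 Graphs

**Definition 4.1 (Graphs).** A *graph* consists of the following data.

- There are finitely many vertices. Each has a genus $h\ge0$ and an unordered set of $k\ge1$ *rims*.
- Each rim carries a cyclically ordered, possibly empty, set of half-edges.
- A vertex with $(h,k)=(0,1)$ has at least three half-edges.
- The half-edges are paired into edges.

Replace each vertex by an oriented surface of genus $h$ whose boundary circles are its rims. Replace each edge by a band compatible with the orientations. The boundary components of the resulting surface are the *faces*. In particular, an empty rim is a face.

For $2g-2+n>0$, let $\mathcal G_{g,n}$ be the set of isomorphism classes of graphs whose surface is connected, has genus $g$, and has $n$ labelled faces. Automorphisms preserve the labels.

If the vertex $u$ has $\ell_u$ half-edges, then Euler's formula reads
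$$2g-2+n=\sum_u\Big(2h_u-2+k_u+\frac{\ell_u}2\Big).\tag{4.1}$$
Each summand is at least $1/2$ and at least $\ell_u/6$. So $\mathcal G_{g,n}$ is finite, and its graphs have at most $3(2g-2+n)$ edges.

### 4.2 Main Theorem

**Definition 4.2 (Weight).** Let $S^{(h)}_k$ be trace functions of order $k$, and let $v_1,\dots,v_n\in\mathcal V$. Assume that the bilinear forms
$$H_{jj'}=D^2S^{(0)}_1(v_j,v_{j'})$$
are non-degenerate. The half-edges cut the rims into arcs, and an arc on the face $j$ receives the point $v_j$.

- A vertex of genus $h$ whose rims have $\ell_1,\dots,\ell_k$ half-edges receives the multilinear form $(D^{\ell_1}\otimes\dots\otimes D^{\ell_k})S^{(h)}_k$, taken at the points of its arcs. It has one slot for each half-edge.
- An edge between the faces $j$ and $j'$, possibly equal, receives $-\sum_\alpha e_\alpha\otimes e^\alpha$, where $H_{jj'}(e_\alpha,e^\beta)=\delta_{\alpha\beta}$. The first factor belongs to the half-edge at which the rim passes from $j$ to $j'$.

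The weight $\mathrm{wt}(\Gamma)$ is the contraction of all these tensors.

**Proposition 4.3.** *Let $S=\sum_{h,k}\frac{\hbar^{2h-2+k}}{k!}S^{(h)}_k(v,\dots,v)$ on $\mathcal V\otimes M_r(\mathbb C)$, with parameter $\operatorname{diag}(p_1,\dots,p_r)$. Let $v_j\in\mathcal V$ be a critical point of $S^{(0)}_1$ for the parameter $p_j$, and let all $H_{jj'}$ be non-degenerate. Then, at $\operatorname{diag}(v_1,\dots,v_r)$,*
$$\int e^Sdv\doteq\exp\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\sum_{j_1,\dots,j_n=1}^rI^{(g)}_n(p_{j_1},\dots,p_{j_n}),$$
*where*
$$I^{(0)}_1=S^{(0)}_1(v_1),\qquad I^{(0)}_2=S^{(0)}_2(v_1,v_2)-\log\det H_{12},$$
*and $I^{(g)}_n=\sum_{\Gamma\in\mathcal G_{g,n}}\mathrm{wt}(\Gamma)/|\mathrm{Aut}\,\Gamma|$ for $2g-2+n>0$.*

*Proof.* Apply Lemma 3.3 to each argument of each $S^{(h)}_k$. The linear part of $S^{(0)}_1$ vanishes, and its quadratic part is $\frac12\sum_{s,t}H_{st}(h_{st},h_{ts})$. So the Hessian has determinant $\pm\prod_{s,t}\det H_{st}$. Together with the values of $S^{(0)}_1$ and $S^{(0)}_2$, this gives $I^{(0)}_1$ and $I^{(0)}_2$.

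All other Taylor terms are the vertices of Definition 4.2, with an index in $\{1,\dots,r\}$ on each arc. The covariance pairs $h_{st}$ only with $h_{ts}$, and it is $\hbar$ times the edge tensor. In a Wick pairing the indices are therefore constant along faces, and each face carries one free index. By (4.1) a connected graph carries the power $\hbar^{2g-2+n}$.

A vertex comes with the factor $1/k!$, and with $1/\ell$ for each rim of length $\ell\ge1$. These compensate the choice of an order of the rims and of a first half-edge on each. The exponential series compensates the order of the vertices. By the orbit–stabiliser formula, each graph is counted with the inverse order of its automorphism group. The logarithm selects connected graphs, and labelling their faces produces $1/n!$. ∎

**Lemma 4.4.** *Let $f_n$ be finitely many symmetric functions. Suppose that for every $r$ the sum $\sum_n\frac1{n!}\sum_{j_1,\dots,j_n\le r}f_n(p_{j_1},\dots,p_{j_n})$ is independent of $p_1,\dots,p_r$. Then every $f_n$ is constant.*

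*Proof.* Repeat the points $p_1,\dots,p_n$ with multiplicities $r_1,\dots,r_n$, and do the same with other points $p'_1,\dots,p'_n$. The difference of the two sums is a polynomial in the $r_j$ which vanishes at all positive integers. Its coefficient of $r_1\cdots r_n$ is $f_n(p_1,\dots,p_n)-f_n(p'_1,\dots,p'_n)$. ∎

*Proof of Theorem 1.1.* The order $\hbar^{-1}$ of the logarithm of (3.2) says that
$$F^{(0)}_{1,0}(x)=F^{(0)}_{0,1}(y)-\operatorname{Tr}(xy)+\text{const}\qquad\text{at }X(y)=x.$$
Differentiating gives $Y(x)=y$.

For the other relations it suffices to take all $x_j$ near $1$, since the coefficients in $a$ of the correlators are rational in the $x_j$. Apply Proposition 4.3 to the first integral in (3.2), with $x=\operatorname{diag}(x_1,\dots,x_r)$. The left side has the logarithm
$$\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\sum_{j_1,\dots,j_n}F^{(g)}_{n,0}(x_{j_1},\dots,x_{j_n}).$$
Lemma 4.4, applied to each coefficient in $\hbar$ and $a$, shows that $F^{(g)}_{n,0}-I^{(g)}_n$ is constant.

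The exponent contains two terms besides the $F^{(h)}_{0,k}$. The linear term $-\operatorname{Tr}(xy)$ does not affect $D^\ell$ for $\ell\ge2$. The term $-\operatorname{Tr}1\cdot\operatorname{Tr}\log y$ is part of $S^{(0)}_2$. A rim carrying $\operatorname{Tr}1$ gives zero unless it is empty. If it is empty, it is a face $j$, and the contribution does not depend on $x_j$. So this term can be dropped modulo $\equiv$.

Finally, $H_{12}(h,h')=\operatorname{Tr}\big(h'\,\Delta X(y_1,y_2)h\big)$, so $\det H_{12}=\pm\det\Delta X(y_1,y_2)$. The interchanged relations follow in the same way from the second integral in (3.2). ∎

The tuple $a$ can be treated as part of the parameter. So each argument $x_j$ may also carry its own tuple $a^{(j)}$.

**Remark 4.5.** Start from any system $\kappa$ and define Laurent series $\varphi_\hbar$ by (2.2). The first identity in (3.2) and the comparison above still apply. They show that only the powers $\hbar^{2g-2+n}$ with $g\ge0$ occur, so $\varphi$ is a system. By (2.1), each moment equals the corresponding cumulant plus terms involving cumulants of smaller total length, or of equal length and smaller $2g-2+n$. Hence $\kappa\mapsto\varphi$ is bijective.

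### 4.3 Examples

*One variable.* For $d=m=1$ we have $\Delta X=(x_1-x_2)/(y_1-y_2)$. Theorem 1.1 gives the relation of [CMSS]:
$$d_1d_2F^{(0)}_{2,0}+\frac{dx_1dx_2}{(x_1-x_2)^2}=d_1d_2F^{(0)}_{0,2}+\frac{dy_1dy_2}{(y_1-y_2)^2}.$$

*Independent GUE matrices.* Here $F^{(0)}_{0,1}=\operatorname{Tr}\log y+\frac12\sum_i\operatorname{Tr}(ya_i)^2$, and all other $F^{(h)}_{0,k}$ vanish. Take $m=1$ and vectors $a^{(j)}\in\mathbb C^d$. Then $x_j=y_j^{-1}+y_j\,a^{(j)}\!\cdot a^{(j)}$. After cancelling powers of $y$, a vertex of valence $\ell$ gives $(-1)^{\ell-1}$, and an edge gives
$$\Pi_{jk}=\big(1-y_jy_k\,a^{(j)}\!\cdot a^{(k)}\big)^{-1}.$$
We obtain
$$F^{(1)}_{1,0}\equiv\frac{\Pi_{11}^3}6-\frac{\Pi_{11}^2}4,\qquad F^{(0)}_{3,0}\equiv\Pi_{12}\Pi_{23}\Pi_{31}+\sum_{\text{cyclic}}(\Pi_{11}-1)\Pi_{12}\Pi_{13}.$$
For $d=1$ and $a=1$, the first expression is $-\frac1{12}+\frac14x^{-4}+\frac{10}6x^{-6}+\dots$. This reproduces the numbers $1$ and $10$ of genus one gluings of a square and of a hexagon.

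For $d\ge3$ the six functions $\Pi_{jk}$ are independent, so the triangle $\Pi_{12}\Pi_{23}\Pi_{31}$ does not cancel against the other terms. Such cycles do not occur in the tree formula of [H1].

## 5. Polynomials in Free Variables

### 5.1 Formal Subordination

Let $M_1,\dots,M_d$ be free, with $d\ge2$. We write $F^{(g)}_{n,0}[M_i]$, $Z_i$ and $Z_i^\vee$ for the functions of the single variable $M_i$ with coefficient $a_i$. The $R$-transform is only defined locally, so we first eliminate the cumulants.

**Proposition 5.1.** *Put $q=\theta_1+\dots+\theta_d-x$. At the critical point which reduces to $\theta_i=x$ for $a=0$,*
$$Z(x)\doteq\int(\det q)^{(d-1)/\hbar-d\nu}\prod_{i=1}^dZ_i(\theta_i)\,d\theta_i.\tag{5.1}$$
*Consequently $F^{(g)}_{n,0}\equiv I^{(g)}_n$, where $I^{(g)}_n$ is formed with $\mathcal V=\mathcal B^d$ and*
$$S^{(h)}_k(\theta^{(1)},\dots,\theta^{(k)})=\sum_{i=1}^dF^{(h)}_{k,0}[M_i]\big(\theta^{(1)}_i,\dots,\theta^{(k)}_i\big)+\delta_{h,0}\delta_{k,1}(d-1)\operatorname{Tr}\log q.\tag{5.2}$$

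*Proof.* Freeness means that
$$Z^\vee(y)=(\det y)^{(1-d)(1/\hbar-\nu)}\prod_iZ_i^\vee(y).$$
Insert this into the first identity of (3.2), and use the second identity for each $Z_i^\vee$. By Fubini's rule we may first perform
$$\int(\det y)^{(1-d)(1/\hbar-\nu)}\,e^{\operatorname{Tr}(qy)/\hbar}\,dy,$$
since its critical point $y=(d-1)q^{-1}$ is non-degenerate. The substitution $y=q^{-1}y'$ shows that this integral is a constant times $(\det q)^{(d-1)(1/\hbar-\nu)-\nu}$. This proves (5.1).

The second claim follows from Proposition 4.3 and Lemma 4.4. The term $-d\operatorname{Tr}1\cdot\operatorname{Tr}\log q$ is dropped as in the proof of Theorem 1.1. ∎

### 5.2 Analytic Subordination

**Assumption 5.2.** For each $i$, the series $W^{(0)}_1[M_i]$ is the Cauchy transform of a probability measure $\mu_i$ with compact support $K_i\subset\mathbb R$. Every $W^{(g)}_n[M_i]$ converges near infinity and extends holomorphically to $(\mathbb P^1\setminus K_i)^n$.

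This holds, for instance, for the GUE and for Haar conjugates of matrices with a fixed spectral distribution. Under this assumption,
$$F^{(g)}_{n,0}[M_i](x_1,\dots,x_n)=(-1)^n\oint W^{(g)}_n[M_i](s_1,\dots,s_n)\prod_{j=1}^n\operatorname{Tr}\log(x_j-s_ja_i)\frac{ds_j}{2\pi\mathrm i},\tag{5.3}$$
with contours close around $K_i$. The right side makes sense whenever $x_j-sa_i$ is invertible for all $s\in K_i$. Changing the branches of the $j$-th logarithm adds a function independent of $x_j$.

Let $(\mathcal A,\tau)$ be the reduced free product of the $(C(K_i),\mu_i)$, with generators $\mathsf m_i$. Put
$$L=x\otimes1-\sum_ia_i\otimes\mathsf m_i,\qquad Y=(\mathrm{id}\otimes\tau)(L^{-1}).$$
Let $\mathcal D$ be the open set of pairs $(x,a)$ for which both $L$ and $Y$ are invertible. It contains all pairs with Hermitian $a_i$ and $\pm\operatorname{Im}x>0$. The next statement shows that the critical point of (5.1) exists and stays non-degenerate on all of $\mathcal D$.

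**Proposition 5.3.** *There are holomorphic maps $\theta_i:\mathcal D\to\mathcal B$, equal to $x$ for $a=0$, with the following properties.*

*(i) The inverse $u_i(s)=(\theta_i-sa_i)^{-1}$ exists for all $s\in K_i$, and*
$$\int u_i\,d\mu_i=Y,\qquad \sum_i\theta_i-x=(d-1)Y^{-1}.$$
*Thus $\theta$ is a critical point of the function $S^{(0)}_1$ in (5.2).*

*(ii) Take two points of $\mathcal D$, the second marked by a prime, and put $\mathring u_i=u_i-Y$. Define operators on $\mathcal B^d$ by*
$$(Tk)_i=T_i(k_i)=\int\mathring u_i\,Y^{-1}k_i\,Y'^{-1}\,\mathring u'_i\,d\mu_i,\qquad(Jk)_i=\sum_{j\ne i}k_j.\tag{5.4}$$
*Then $TJ$ has spectral radius less than $1$. The form $H=D^2S^{(0)}_1(\theta,\theta')$ satisfies*
$$\det H=c\,(\det Y\det Y')^{dm}\det(1-TJ)\neq0$$
*with a constant $c$.*

*Proof.* We use the following standard fact. If $L$ is invertible on a direct sum of two spaces, then $(L^{-1})_{11}$ is invertible if and only if $L_{22}$ is. In that case its inverse is the Schur complement $L_{11}-L_{12}L_{22}^{-1}L_{21}$.

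Write $\mathcal H_i=L^2(\mu_i)=\mathbb C\xi\oplus\mathring{\mathcal H}_i$, where $\xi$ is the constant function $1$. The algebra $\mathcal A$ acts from the left on
$$\mathcal H=\mathbb C\xi\oplus\bigoplus_{\ell\ge1}\ \bigoplus_{i_1\ne i_2\ne\dots\ne i_\ell}\mathring{\mathcal H}_{i_1}\otimes\dots\otimes\mathring{\mathcal H}_{i_\ell},$$
where consecutive indices differ. Let $\mathcal E_i$ be the sum of the summands with $i_\ell=i$. We suppress the factor $\mathbb C^m$.

The compression of $L$ to $\xi^\perp$ is a direct sum of operators $L_i$ on $\mathcal E_i$. Since $Y$ is invertible, so is every $L_i$. Put
$$\chi_i=L_i^{-1}\big(a_i\otimes(\mathsf m_i-\tau(\mathsf m_i))\xi\big)\in\mathcal B\otimes\mathcal E_i,\qquad\rho_i=a_i\,\langle\mathsf m_i\xi,\ \xi+\chi_i\rangle\in\mathcal B.$$
The Schur complement formula gives
$$Y^{-1}=x-\sum_i\rho_i,\qquad L^{-1}\xi=\Big(\xi+\sum_i\chi_i\Big)Y.$$
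Define $\theta_i=x-\sum_{j\ne i}\rho_j$. These maps are holomorphic, and $\sum_i\theta_i-x=(d-1)Y^{-1}$.

Now fix $i$ and use the second decomposition
$$\mathcal H=\Big(\mathbb C\xi\oplus\bigoplus_{j\ne i}\mathcal E_j\Big)\otimes\mathcal H_i.$$
On $\xi\otimes\mathcal H_i$ the operator $\mathsf m_i$ is multiplication by $s$. Apart from this, all generators act on the first factor only. So the compression of $L$ to the complement of $\xi\otimes\mathcal H_i$ is $\bigoplus_{j\ne i}L_j\otimes1$, which is invertible.

The corresponding Schur complement is multiplication by $\theta_i-sa_i$ on $L^2(\mu_i)$. It is invertible, so $\theta_i-sa_i$ is invertible at every point of the support $K_i$. Moreover,
$$L^{-1}\xi=\Big(\xi+\sum_{j\ne i}\chi_j\Big)\otimes u_i.$$
Comparing the two expressions for $L^{-1}\xi$ gives
$$Y=\int u_i\,d\mu_i,\qquad\chi_iY=\Big(\xi+\sum_{j\ne i}\chi_j\Big)\otimes\mathring u_i.$$
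The gradient of $S^{(0)}_1$ in $\theta_i$ is $-\int u_i\,d\mu_i+(d-1)q^{-1}$, so (i) follows.

Iterating the formula for $\chi_iY$, we find that the component of $L^{-1}\xi$ of type $(i_1,\dots,i_\ell)$ is
$$R_{i_1\dots i_\ell}(s_1,\dots,s_\ell)=\mathring u_{i_1}(s_1)\,Y^{-1}\,\mathring u_{i_2}(s_2)\cdots Y^{-1}\,\mathring u_{i_\ell}(s_\ell).$$
Therefore
$$T_{i_1}\cdots T_{i_\ell}(k)=\int R_{i_1\dots i_\ell}(s_1,\dots,s_\ell)\,Y^{-1}k\,Y'^{-1}\,R'_{i_\ell\dots i_1}(s_\ell,\dots,s_1)\prod_{t=1}^{\ell} d\mu_{i_t}(s_t).\tag{5.5}$$
The blocks of $(TJ)^\ell$ are sums of these operators over sequences whose consecutive indices differ. The components of $L^{-1}\xi$ and of $L'^{-1}\xi$ are square summable. So (5.5) and the Cauchy–Schwarz inequality give $\sum_\ell\|(TJ)^\ell\|<\infty$. Hence the spectral radius is less than $1$.

Finally,
$$H(h,h')=\sum_i\int\operatorname{Tr}(u_ih_iu'_ih'_i)\,d\mu_i-\frac1{d-1}\sum_{i,j}\operatorname{Tr}(Yh_jY'h'_i).$$
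Put $k_i=Yh_iY'$ and note that $(J^{-1})_{ij}=\frac1{d-1}-\delta_{ij}$. Then
$$H(h,h')=\sum_i\operatorname{Tr}\Big(\big((T-J^{-1})k\big)_i\,h'_i\Big).$$
Since $T-J^{-1}=-(1-TJ)J^{-1}$, the formula for $\det H$ follows. ∎

**Theorem 5.4 (Subordination in all orders and genera).** *Let $M_1,\dots,M_d$ be free and satisfy Assumption 5.2. Form $I^{(g)}_n$ from (5.2) and (5.3) at the points $\theta(x_j,a)$. Then $d_1\cdots d_nI^{(g)}_n$ is holomorphic wherever all $(x_j,a)$ lie in $\mathcal D$. Its Taylor series at $a=0$ is $d_1\cdots d_nF^{(g)}_{n,0}$.*

*Proof.* By Proposition 5.3(i), the contours in (5.3) can be chosen locally uniformly and $q$ is invertible. So the vertex tensors are locally holomorphic. By Proposition 5.3(ii), so are the edge tensors and $\log\det H_{12}$.

In a weight, an undifferentiated logarithm occurs only on an empty rim. If this rim is the face $j$, then $d_j$ removes the choice of branch. Hence $d_1\cdots d_nI^{(g)}_n$ is single-valued.

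The Taylor series of $\theta$ at $a=0$ is the unique formal critical point of Proposition 5.1. That proposition gives the last claim. ∎

### 5.3 Linearisation

We use a form of the self-adjoint linearisation of [An1]. A monomial $M_{i_1}\cdots M_{i_\ell}$ is the upper right entry of $(1-\sum_se_{s,s+1}\otimes M_{i_s})^{-1}$. Taking direct sums, we can write
$$\tfrac12P=\alpha\,U^{-1}\beta,\qquad U=1-\sum_in_i\otimes M_i,$$
with strictly upper triangular $n_i$, a constant row $\alpha$ and a constant column $\beta$. Put
$$x(z)=\begin{pmatrix}z&\alpha&\beta^*\\\alpha^*&0&1\\\beta&1&0\end{pmatrix},\qquad a_i=\begin{pmatrix}0&0&0\\0&0&n_i^*\\0&n_i&0\end{pmatrix}.\tag{5.6}$$
Then
$$x(z)-\sum_ia_i\otimes M_i=\begin{pmatrix}z&c\\c^*&Q\end{pmatrix},\qquad c=(\alpha,\beta^*),\quad Q=\begin{pmatrix}0&U^*\\U&0\end{pmatrix},$$
and $cQ^{-1}c^*=P$. For linear $P$ one may simply take $m=1$ and $x(z)=z$, and all proofs below still apply.

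*Proof of Theorem 1.2.* Replace $a$ by $\epsilon a$, with $\epsilon\in\mathbb C$. The two off-diagonal blocks of $Q$ remain unipotent and triangular. So $L$ is invertible if and only if $z-P(\epsilon\mathsf m)$ is, and
$$L^{-1}=\begin{pmatrix}0&0\\0&Q^{-1}\end{pmatrix}+\begin{pmatrix}1\\-Q^{-1}c^*\end{pmatrix}\big(z-P(\epsilon\mathsf m)\big)^{-1}\begin{pmatrix}1&-cQ^{-1}\end{pmatrix}.$$
It follows that, as $z\to\infty$,
$$z\det Y\longrightarrow\det(\mathrm{id}\otimes\tau)(Q^{-1})=\pm1,$$
uniformly for $|\epsilon|\le2$. Hence $(x(z),\epsilon a)\in\mathcal D$ for $|\epsilon|\le2$ and all large $z$.

For matrices $M_i$ of any size,
$$\det\Big(x(z)-\epsilon\sum_ia_i\otimes M_i\Big)=\pm\det\big(z-P(\epsilon M)\big).$$
The logarithm of this equation is an identity of cyclic words, so it may be inserted into any system. As power series in $\epsilon$, this gives
$$(-1)^n\partial_{z_1}\cdots\partial_{z_n}F^{(g)}_{n,0}\big(x(z_1),\dots,x(z_n)\big)=W^{(g)}_n[P(\epsilon M)].$$
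By Theorem 5.4, the left side is the Taylor series of $(-1)^n\partial_{z_1}\cdots\partial_{z_n}I^{(g)}_n$. This function is holomorphic for $|\epsilon|<2$ and large $z_j$. Its Laurent coefficients in the $z_j$ are therefore the moments of $P(\epsilon M)$, which are polynomials in $\epsilon$.

Setting $\epsilon=1$ proves both formulas. In the second order formula we also use that $\log\det H\equiv\log\det(1-TJ)$.

It remains to determine when $(x(z),a)\in\mathcal D$. Off the spectrum of $P(\mathsf m)$, the function $\det Y(z)$ is holomorphic and not identically zero. So its zeros are discrete. For $\operatorname{Im}z>0$ we have $\operatorname{Im}Y(z)\le0$, so $\det(Y(z)-\mathrm i\delta)\ne0$ for all $\delta>0$. By Hurwitz's theorem, $\det Y$ has no zero in the upper half-plane. The lower half-plane follows from $Y(\bar z)=Y(z)^*$. Theorem 5.4 now gives the claimed holomorphy. ∎

## 6. Relation to Topological Recursion

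**Definition 6.1.** The variable $M_i$ is *algebraic* if $\mathbb P^1\setminus K_i$ is an open subset of a compact Riemann surface $\Sigma_i$, the coordinate $s$ extends meromorphically to $\Sigma_i$, and every $W^{(g)}_n[M_i]$ extends meromorphically to $\Sigma_i^n$.

This covers the ensembles whose correlators are computed by TR on a compact curve with physical sheet $\mathbb P^1\setminus K_i$.

*Proof of Theorem 1.3(a).* Move the contour in
$$\int(\theta-sa_i)^{-1}d\mu_i=\oint W^{(0)}_1[M_i](s)\,(\theta-sa_i)^{-1}\frac{ds}{2\pi\mathrm i}$$
to the roots of $\det(\theta-sa_i)$ and to infinity. The residues show that the integral is an algebraic function of $\theta$. So the critical equations for $\theta(z)$ are algebraic. Their Jacobian is invertible by Proposition 5.3(ii). Hence the entries of $\theta_i(z)$ are algebraic functions of $z$.

Choose a small disc of values $z$ on which the roots of each $\det(\theta_i(z)-sa_i)$ have constant multiplicities. Each root is a holomorphic map from the disc to $\mathbb P^1\setminus K_i\subset\Sigma_i$. Adjoin to $\mathbb C(z)$ the entries of all $\theta_i(z)$ and the pullbacks of the function fields of the $\Sigma_i$ under these maps. This is a finite extension. Let $\Sigma$ be its Riemann surface. It does not depend on $g$ or $n$.

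Carry out the derivatives in Theorem 1.2. The result is rational in the $z_j$, in the entries of $\theta_i(z_j)$ and their derivatives, and in contour integrals of the $W^{(h)}_k[M_i]$ against rational functions of $s$. The poles of these rational functions lie at the above roots or at infinity.

Evaluate the integrals by residues. They become rational expressions in the roots, in the entries of the $\theta_i(z_j)$ and their derivatives, and in derivatives of $W^{(h)}_k[M_i]$ at points where it is holomorphic. All these quantities are meromorphic on $\Sigma^n$. ∎

For part (b), consider the pairs $(z,\theta)\in\mathbb C\times\mathcal B^d$ for which $q=\sum_i\theta_i-x(z)$ and all $\theta_i-sa_i$ with $s\in K_i$ are invertible. The equations $\partial_\theta S^{(0)}_1=0$ define an analytic subset.Let $\mathcal C$ be the irreducible component containing the graph of $\theta(z)$. It is a curve, by Proposition 5.3(ii). The function
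$$y=-\partial_zS^{(0)}_1=(d-1)(q^{-1})_{11}$$
on $\mathcal C$ continues $W^{(0)}_1[P]$. By Theorem 1.2, the differentials
$$\omega^{(g)}_n=W^{(g)}_n[P]\,dz_1\cdots dz_n+\delta_{g,0}\delta_{n,2}\frac{dz_1dz_2}{(z_1-z_2)^2}$$
continue meromorphically to the smooth part of $\mathcal C$, which is connected.

**Definition 6.2.** A point $p\in\mathcal C$ is a *regular ramification point* if the Hessian of $S^{(0)}_1$ in all variables $(z,\theta)$ is invertible at $p$, and $dz$ has a simple zero at $p$.

The first condition makes $\mathcal C$ smooth at $p$, with local coordinate $y$. Let $\sigma$ be the local involution with $z\circ\sigma=z$. The *loop equations* state, for generic points $I$ near $p$, that
$$\omega^{(g)}_{|I|+1}(\zeta,I)+\omega^{(g)}_{|I|+1}(\sigma\zeta,I)$$
is holomorphic at $\zeta=p$, and that
$$\omega^{(g-1)}_{|I|+2}(\zeta,\sigma\zeta,I)+\sum_{\substack{g_1+g_2=g\\I_1\sqcup I_2=I}}\omega^{(g_1)}_{|I_1|+1}(\zeta,I_1)\,\omega^{(g_2)}_{|I_2|+1}(\sigma\zeta,I_2)$$
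is holomorphic there with at least a double zero. They determine the polar parts at $p$ recursively, as in blobbed TR [BS].

*Proof of Theorem 1.3(b).* Regard $P$ as a single variable, with $m=1$ and $a=1$, and put
$$\omega^{\vee,(g)}_n=d_1\cdots d_nF^{(g)}_{0,n}[P]+\delta_{g,0}\delta_{n,2}\frac{dy_1dy_2}{(y_1-y_2)^2}.$$
We use two known results on one variable.

1. Near $z=\infty$, the $\omega^{(g)}_n$ are obtained from the $\omega^{\vee,(h)}_k$ by the universal $x$-$y$ formula, which is a finite differential expression [BCGLS, H2].
2. Suppose that $dy(p)\ne0$ and that $dz$ has a simple zero at $p$. Suppose also that all $\omega^{\vee,(h)}_k$ are holomorphic near $(p,\dots,p)$, apart from the displayed double pole. Then the differentials produced by that formula satisfy the loop equations at $p$ ([A1], see also [A2, §4]).

It therefore suffices to continue $d_1\cdots d_nF^{(g)}_{0,n}[P]$ meromorphically along $\mathcal C$, with no pole at $(p,\dots,p)$.

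Let $Z_P$ and $Z_P^\vee$ be the functions of Section 3 for the variable $P$, with $r\times r$ matrix arguments $\mathsf z$ and $\mathsf y$. The determinant identity of Section 5.3 gives $Z_P(\mathsf z)\doteq Z(x(\mathsf z))$. Combine this with (3.2), (5.1) and Fubini's rule:
$$Z_P^\vee(\mathsf y)\doteq\int e^{\operatorname{Tr}(\mathsf{zy})/\hbar}\,(\det q)^{(d-1)/\hbar-d\nu}\prod_iZ_i(\theta_i)\;d\theta\,d\mathsf z.$$
As in the proof of Theorem 1.2, all coefficients in $\hbar$ converge when $\mathsf z$ is near a large multiple of the identity. The Hessian is invertible there because $dy/dz\ne0$.

Apply Proposition 4.3 and Lemma 4.4 with $\mathcal V=\mathbb C\oplus\mathcal B^d$. They express $F^{(g)}_{0,n}[P]$, modulo $\equiv$, through vertex tensors which are locally holomorphic on $\mathcal C$, and through the forms $\tilde H(p_j,p_{j'})=D^2S^{(0)}_1$ taken in all variables $(z,\theta)$. This gives the meromorphic continuation.

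The form $\tilde H(p,p)$ is the Hessian of Definition 6.2. So all $\tilde H(p_j,p_{j'})$ are invertible for $p_j,p_{j'}$ near $p$, and the continuation is holomorphic there. ∎

**Example 6.3.** Let $P=M_1+\dots+M_d$, where the $M_i$ are independent Haar conjugates of a traceless matrix with eigenvalues $\pm1$. The higher correlators of each $M_i$ vanish, so each satisfies TR trivially. With $m=1$ all $\theta_i$ coincide, and
$$y=\frac{\theta}{\theta^2-1},\qquad z=\theta+\frac{d-1}{\theta},\qquad T_i=\frac1{\theta\theta'}.$$
Hence
$$\det(1-TJ)=\Big(1-\frac{d-1}{\theta\theta'}\Big)\Big(1+\frac1{\theta\theta'}\Big)^{d-1},$$
and Theorem 1.2 gives
$$\omega^{(0)}_2=\frac{d\theta\,d\theta'}{(\theta-\theta')^2}-(d-1)\frac{d\theta\,d\theta'}{(1+\theta\theta')^2}.$$
This has a pole off the diagonal, so it is not a Bergman kernel. Ordinary TR is thus not preserved even by free sums.

The loop equations do hold at the spectral edges $\theta=\pm\sqrt{d-1}$ for $d\ge3$. Indeed, in the variables $(q,\theta_1,\dots,\theta_d)$ the Hessian is diagonal, with the non-zero entries $-(d-1)/q^2$ and $\int u_i^2\,d\mu_i$. So both edges are regular ramification points.

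## References

[A1] A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, *A universal formula for the $x-y$ swap in topological recursion*, arXiv:2212.00320.

[A2] The same authors, *Degenerate and irregular topological recursion*, arXiv:2408.02608.

[A3] The same authors, *KP integrability through the $x-y$ swap relation*, arXiv:2309.12176.

[An1] G. W. Anderson, *Convergence of the largest singular value of a polynomial in independent Wigner matrices*, Ann. Probab. 41 (2013).

[An2] G. W. Anderson, *Preservation of algebraicity in free probability*, arXiv:1406.6664.

[Ba] S. Barannikov, *Modular operads and Batalin–Vilkovisky geometry*, Int. Math. Res. Not. (2007).

[BCDF] S. Belinschi, M. Capitaine, S. Dallaporta, M. Février, *Fluctuations of the Stieltjes transform of the empirical spectral distribution of selfadjoint polynomials in Wigner and deterministic diagonal matrices*, arXiv:2107.10031.

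[BCGLS] G. Borot, S. Charbonnier, E. Garcia-Failde, F. Leid, S. Shadrin, *Functional relations for higher-order free cumulants*, arXiv:2112.12184.

[BMS] S. Belinschi, T. Mai, R. Speicher, *Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem*, J. reine angew. Math. 732 (2017).

[BS] G. Borot, S. Shadrin, *Blobbed topological recursion: properties and applications*, Math. Proc. Cambridge Philos. Soc. 162 (2017).

[CMSS] B. Collins, J. Mingo, P. Śniady, R. Speicher, *Second order freeness and fluctuations of random matrices III. Higher order freeness and free cumulants*, Doc. Math. 12 (2007).

[DMB] M. Diaz, J. Mingo, S. Belinschi, *On the global fluctuations of block Gaussian matrices*, Probab. Theory Related Fields 176 (2020).

[EO] B. Eynard, N. Orantin, *Invariants of algebraic curves and topological expansion*, Commun. Number Theory Phys. 1 (2007).

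[H1] A. Hock, *On the $x$-$y$ symmetry of correlators in topological recursion via loop insertion operator*, arXiv:2201.05357.

[H2] A. Hock, *A simple formula for the $x$-$y$ symplectic transformation in topological recursion*, arXiv:2211.08917.

[H3] A. Hock, *Laplace transform of the $x-y$ symplectic transformation formula in topological recursion*, arXiv:2304.03032.

[Ha] U. Haagerup, *On Voiculescu's $R$- and $S$-transforms for free non-commuting random variables*, Fields Inst. Commun. 12 (1997).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[K] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. 147 (1992).

[L] F. Lehner, *On the computation of spectra in free probability*, J. Funct. Anal. 183 (2001).

[MZ] S. Mandt, M. R. Zirnbauer, *Zooming in on local level statistics by supersymmetric extension of free probability*, J. Phys. A 43 (2010).

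[P] F. Parraud, *Asymptotic expansion of smooth functions in deterministic and iid Haar unitary matrices, and application to tensor products of matrices*, arXiv:2302.02943.

[PV] L. Pastur, V. Vasilchuk, *On the law of addition of random matrices: covariance and the central limit theorem for traces of resolvent*, CRM Proc. Lecture Notes 42 (2007).

[V] D. Voiculescu, *Operations on certain non-commutative operator-valued random variables*, Astérisque 232 (1995).
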